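\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\LSP}{\mathfrak{sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
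\newcommand{\form}{\langle\cdot,\cdot\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Quaternionic K\"ahler Metrics of Cohomogeneity One]
{The Classification of Quaternionic K\"ahler Metrics of Cohomogeneity One
under Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  In dimensions $4n\geqslant8$ we determine (i)~all germs of quaternionic
  K\"ahler metrics, with scalar curvature of either sign, on which a
  reductive group acts properly with cohomogeneity one, (ii)~all complete
  metrics of this kind, up to covering, (iii)~all compact quaternionic
  K\"ahler orbifolds of cohomogeneity one, up to finite quotients.  Apart
  from symmetric spaces, only two explicit families occur.  It follows
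  that a compact simply-connected $3$-Sasakian manifold of dimension at
  least~$11$ whose isometry group has cohomogeneity one is the reduction
  of a sphere by a circle with weights $(1,\dots,1,\ell)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}
An isometric group action has cohomogeneity one if some orbit is a
hypersurface.  Invariant Einstein metrics are then governed by ordinary
differential equations, and when the holonomy is special one may hope to
find every solution.  We do this for quaternionic K\"ahler metrics, that is,
metrics with holonomy in $Sp(n)Sp(1)$ and non-zero scalar curvature, when
$n\geqslant2$ and the group is reductive.

Dancer \& Swann~\cite{DS} proved that a compact quaternionic K\"ahler
manifold with a cohomogeneity-one action of a compact semi-simple group is
symmetric; see also \cite{AP,PV}.  This is a special case of the
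LeBrun--Salamon conjecture, of which proofs have recently appeared in the
preprints \cite{OAI,HLW}; see also~\cite{Fu}.  Those results, which we do
not use, settle the case of compact manifolds.  They do not apply to
incomplete metrics, to negative scalar curvature or to orbifolds, and in
each of these settings there are non-symmetric examples.  For incomplete
metrics of positive scalar curvature and compact simple groups, Dancer \&
Swann found a list of possibilities and asked which of them occur.  They
also left open the classification of $3$-Sasakian manifolds whose isometry
group has cohomogeneity one \cite[Remarks 7.2 and~9.5]{DS}.

Our main result, Theorem~\ref{thm:local}, assumes neither compactness nor
completeness of the manifold, nor a sign for the scalar curvature, and the
group need be neither compact nor semi-simple.  It says that a quaternionic
K\"ahler metric on which a reductive group acts properly with cohomogeneity
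one is either locally symmetric or locally given by one of the two
formul\ae{} \eqref{eq:join} and~\eqref{eq:unitary}.

The global classifications are then read off from these formul\ae.  The
complete examples of negative scalar curvature are found in
Theorem~\ref{thm:complete}.  If the group is compact, they are quaternionic
hyperbolic space and one metric on each of the bundles
$T\C P(n)\otimes\mathcal O(j)$, $j\geqslant1$.  Theorem~\ref{thm:orbifold}
shows that a compact orbifold of cohomogeneity one is a finite quotient of a
Wolf space or of a Galicki--Lawson orbifold with weights $(k,\dots,k,\ell)$.
Theorem~\ref{thm:3S} answers the question on $3$-Sasakian manifolds in
dimensions at least~$11$.

As in~\cite{DS}, the main tool is a moment map, but we work at a single
point rather than on the twistor space.  The value of the moment map there is
a linear map $\fg\to\so(3)$, and it determines the germ of the metric.  Its
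failure to be a homomorphism is measured by the three K\"ahler forms, whose
ranks are known.  Comparing these with the ranks of the
Kirillov--Kostant--Souriau forms reduces the problem to Lie algebras of rank
at most two.

We make no claim that the metrics in the two families are new.  The first
family comes from Swann's associated bundles and joins~\cite{Swann} and from
the metrics on nilpotent orbits studied by Kobak \& Swann~\cite{KS}, who
proved uniqueness of the hyperK\"ahler potential on orbits of cohomogeneity
two and exploited the subalgebra $\so(4,\C)$ that appears below.  The second
consists of quotients of the type introduced by Galicki \&
Lawson~\cite{GL}, and their non-compact analogues; compare
\cite{Galicki,Dyckmanns}.  To recognise the symmetric cases we use the shared
orbits of Brylinski \& Kostant~\cite{BK}, following~\cite{DS}.  Our
contribution is the proof that there is nothing else.

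Two hypotheses remain.  In dimension four the results are false, because of
Hitchin's solutions~\cite{Hitchin}.  For non-reductive groups there are
further complete examples \cite{CDJL,CST}, and we do not classify those.

\section{Hypotheses}
\label{sec:hypotheses}
Let $(M,g)$ be a connected quaternionic K\"ahler manifold of dimension
$4n\geqslant8$, scaled to have scalar curvature $4n(n+2)\eps$ with
$\eps=\pm1$.  A frame of the quaternionic bundle~$Q$ is a triple
$J_1,J_2,J_3=J_1J_2$ of complex structures, and we put
$\omega_a=g(J_a\cdot,\cdot)$.  We identify $\so(3)$ with $(\R^3,\times)$, and
$(a,b,c)$ always denotes a cyclic permutation of $(1,2,3)$.  The Levi-Civita
connection form~$\alpha$ on the bundle of frames of~$Q$ satisfies
\begin{equation}
  \label{eq:curvature}
  d\alpha_a+\alpha_b\wedge\alpha_c=-\eps\omega_a .
\end{equation}
The metric is Einstein, hence real analytic, and Killing fields
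preserve~$Q$; see~\cite{Besse}.

Let $G$ be a connected Lie group whose Lie algebra~$\fg$ is reductive.  We
assume that $G$ acts effectively, properly and isometrically, and that the
orbit through $x\in M$ is a hypersurface.  Properness holds for any closed
subgroup of the isometry group.  The isotropy group of~$x$ is compact, and
its Lie algebra~$\fh$ contains no non-zero ideal of~$\fg$.  Fix an invariant
non-degenerate symmetric form $\form$ on~$\fg$ which is minus the Killing
form on $[\fg,\fg]$, up to a positive factor on each simple ideal, and is
positive definite on the centre.  It is positive definite on~$\fh$.  We use
it to identify $\fg^*$ with~$\fg$.

\section{Moment Maps}
\label{sec:moment}
In this section we encode the metric in a curve of linear maps
$\fg\to\R^3$, and show that one point of the curve determines the rest.

Let $\gamma(t)$ be a unit speed geodesic normal to the orbit at
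$x=\gamma(0)$, and choose a frame of~$Q$ that is parallel along~$\gamma$.
For $X\in\fg$, let $\mu(t)(X)\in\R^3$ be the value of~$\alpha$, at this
frame, on the lift of the Killing field~$X$.  Up to scale, $\mu$ is the
moment map of~\cite{GL}.  Put
\begin{equation*}
  \Omega(X,Y)=\mu([X,Y])-\mu(X)\times\mu(Y).
\end{equation*}
For small~$t$ we have $T_{\gamma(t)}M=\R\partial_t\oplus\fg/\fh$.  Let
$X_a\in\fg/\fh$ represent $J_a\partial_t$.  For $v\in\C^3$ write
$\mu_v=\sum v_a\mu_a$, and similarly $\Omega_v$ and~$X_v$.  The letter~$u$
will denote a real unit vector, and $w$ a non-zero complex null vector.

\begin{lemma}
  \label{lem:basic}
  \textup{(i)} On $\R\partial_t\oplus\fg$ we have
  $\eps\omega_a=\Omega_a-dt\wedge\mu_a'$.

  \textup{(ii)} The common kernel of the $\Omega_a$ is~$\fh$.  The kernel
  of~$\Omega_u$ is $\fh\oplus\R X_u$, and $\Omega_w$ has rank~$2n$.

  \textup{(iii)} The restriction $\mu|_\fh$ is the isotropy representation
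  on~$Q$, and $\mu$ is $\fh$-equivariant.

  \textup{(iv)} We have
  \begin{equation}
    \label{eq:flow}
    \Omega_a(X_b,X_c)=\eps,\qquad \mu_a'=\Omega_c(X_b,\cdot).
  \end{equation}
\end{lemma}

\begin{proof}
  Translating the parallel frame by~$G$ maps $G\times\R$ into the bundle of
  frames.  The pull-back of~$\alpha$ is $\mu(t)\circ\vartheta$, where
  $\vartheta$ is the left-invariant Maurer--Cartan form.  So (i) follows
  from~\eqref{eq:curvature}.

  The kernel of~$\omega_u$ on the hyperplane $\partial_t^\perp$ is spanned
  by $J_u\partial_t$.  The form~$\omega_w$ has rank~$2n$.  Its kernel is an
  eigenspace of a complex structure, so it is not contained in the
  complexification of a real hyperplane, and restriction to
  $\partial_t^\perp$ does not lower the rank.  This gives~(ii).

  An element of~$\fh$ lifts to a vertical vector, and
  $\Omega(\fh,\cdot)=0$ is the equation of equivariance.  This gives~(iii).
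  Finally, $\omega_a(X_b,X_c)=1$ and
  $\omega_c(X_b,\cdot)=-g(X_a,\cdot)=-\omega_a(\partial_t,\cdot)$, which
  gives~(iv).
\end{proof}

Regarding bilinear forms as maps $TM\to T^*M$, we recover the metric as
\begin{equation}
  \label{eq:recover}
  g=\omega_1\omega_2^{-1}\omega_3 .
\end{equation}

\begin{proposition}[Uniqueness]
  \label{prop:unique}
  The Lie algebra~$\fg$ and the map~$\mu(0)$ determine $\eps$, the
  curve~$\mu(t)$ up to reversal of~$t$, and the germ of~$g$ with its action
  of~$\fg$.
\end{proposition}

\begin{proof}
  The map $\mu(0)$ determines~$\fh$ and the lines $\R X_a$.  The sign of the
  product of the three numbers $\Omega_a(X_b,X_c)$ does not depend on the
  generators of these lines, so $\eps$ is determined.  The first equation
  in~\eqref{eq:flow} then fixes the $X_a$ up to a common sign.

  Let $\fm=\fh^\perp$.  As $\dim\fm$ is odd, for every linear map
  near~$\mu(0)$ each $\Omega_a|_\fm$ has a one-dimensional kernel, which
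  varies smoothly.  Thus \eqref{eq:flow} is an ordinary differential
  equation for~$\mu$ with smooth right-hand side.  Its solution determines
  the metric by Lemma~\ref{lem:basic}(i) and~\eqref{eq:recover}.
\end{proof}

The same construction may be carried out over~$\C$, which will let us treat
all real forms at once.  Suppose that $\fg$ is semi-simple and fix
$\fh^\C\subset\fg^\C$.  Let $\mathcal A$ be the Zariski open set of linear
maps $\mu\colon\fg^\C\to\C^3$ for which each $\Omega_a|_{\fm^\C}$ has a
one-dimensional kernel~$\C X_a$ and the numbers $\Omega_a(X_b,X_c)$ are
non-zero.  Normalising these numbers to be~$1$, equation~\eqref{eq:flow}
defines a holomorphic vector field on~$\mathcal A$, up to sign.

Let $\mu(\tau)$ be the flow line through~$\mu$, and let $F$ be the curvature
of $\mu(\tau)\circ\exp^*\vartheta$ near the origin of $\C\times\fm^\C$.  Let
$g_\mu$ be the symmetric part of $-F_1F_2^{-1}F_3$.  We shrink $\mathcal A$
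to the Zariski open subset where $g_\mu$ is defined and non-degenerate at the
origin.  If $\mu$ comes from a quaternionic K\"ahler manifold, then
$\mu\in\mathcal A$, and $g_\mu$ is the holomorphic extension of~$\eps g$,
with $\tau=\sqrt\eps\,t$.

\begin{lemma}
  \label{lem:permanence}
  Let $\mathcal C$ be an irreducible algebraic curve in~$\mathcal A$.  If
  $g_\mu$ is locally symmetric for uncountably many $\mu\in\mathcal C$, then
  it is so for all $\mu\in\mathcal C$.
\end{lemma}

\begin{proof}
  Locally on~$\mathcal A$, the Taylor coefficients of~$g_\mu$ are
  holomorphic in~$\mu$.  So the condition $\nabla R=0$ defines a closed
  analytic subset of~$\mathcal C$, which is either countable or the whole
  curve.
\end{proof}

We also need a converse to Lemma~\ref{lem:basic}.

\begin{lemma}
  \label{lem:converse}
  Let $\mu(r)$ be a curve of linear maps $\fg\to\R^3$, constant on a
  subalgebra~$\fh$, with $\Omega(\fh,\cdot)=0$.  Suppose that the forms
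  $\omega_a=\eps(\Omega_a-dr\wedge\partial_r\mu_a)$ are the K\"ahler forms
  of a quaternion-Hermitian inner product on $\R\partial_r\oplus\fg/\fh$
  with $\partial_r\perp\fg/\fh$.  Then these inner products define locally a
  $\fg$-invariant quaternionic K\"ahler metric with moment map~$\mu$.
\end{lemma}

\begin{proof}
  The form $\alpha=\mu(r)\circ\vartheta$ satisfies~\eqref{eq:curvature}, and
  right translation by $\exp\fh$ rotates the~$\omega_a$.  So the metric
  descends to the local quotient.  The Bianchi identity reads
  $d\omega_a=\alpha_c\wedge\omega_b-\alpha_b\wedge\omega_c$.  Hence
  $\sum\omega_a^2$ is closed and the $\omega_a$ generate a differential
  ideal.  For $n\geqslant2$ these two conditions imply that the metric is
  quaternionic K\"ahler \cite[Appendix]{Swann}.  The same identity
  determines~$\alpha$, which is therefore the Levi-Civita connection on~$Q$.
\end{proof}

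\section{Two Families of Metrics}
\label{sec:families}
We now write down the solutions that will appear in the classification.

\subsection{Joins}
\label{sec:joins}
Call a subalgebra $\fs\cong\su(2)$ of~$\fg$ \emph{long} if $\fs^\C$ is the
subalgebra of a long root in a simple ideal of~$\fg^\C$.  Equivalently,
$\fg^\C/\fs^\C$ is a sum of $\fs^\C$-modules of dimensions one and two;
see~\cite{Wolf}.

Suppose that $\fg$ is semi-simple and that $\fs_+,\fs_-$ are commuting long
subalgebras, with each simple ideal containing at least one of them.  Suppose
also that $\form$ is positive definite on their common centraliser~$\fk$.
Choose bases with $[E^\pm_a,E^\pm_b]=E^\pm_c$, and scale $\form$ so that
$\inp{E^\pm_a}{E^\pm_a}=\frac12$.  We have
\begin{equation*}
  \fg=\fs_+\oplus\fs_-\oplus\fk\oplus\fp_+\oplus\fp_-\oplus\fp_0,
\end{equation*}
where only $\fs_\pm$ acts non-trivially on~$\fp_\pm$, and both act
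non-trivially on~$\fp_0$.  Let $\pi_\pm\colon\fg\to\fs_\pm=\R^3$ be the
projections and put
\begin{equation}
  \label{eq:join-mu}
  \mu=s\pi_++(1-s)\pi_-,\qquad \sigma=\pi_+-\pi_- .
\end{equation}
Let $\fh$ be the sum of~$\fk$ and the diagonal~$\su(2)$.  Write
$\fp_0=\fp_0'\oplus\fp_0''$, where $\fp_0''$ is the part that commutes with
the diagonal.

On $\fs_+\oplus\fs_-$ we have $\Omega_a=s(1-s)\,\sigma_b\wedge\sigma_c$, and
$\partial_s\mu=\sigma$.  On the other summands
$\Omega_a=\inp{A_a\cdot}{\cdot}$ with $A_a=2s\ad E^+_a+2(1-s)\ad E^-_a$.
Thus on $\fp_+$ and~$\fp_-$ the $A_a$ are $s$ and $1-s$ times a quaternionic
structure.  The space~$\fp_0$ is a sum of copies of~$\HH$, on which
$A_1\xi=s\,i\xi-(1-s)\,\xi i$, and similarly for $j$ and~$k$.  Here
$A_a=PJ_a$ for a quaternionic structure~$J_a$, where $P=1$ on $\im\HH$ and
$P=(2s-1)^2$ on~$\R$.  Lemma~\ref{lem:converse} gives the metric
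\begin{equation}
  \label{eq:join}
  \begin{split}
    \eps g={}&\frac{ds^2}{s(1-s)}+s(1-s)(\sigma_1^2+\sigma_2^2+\sigma_3^2)\\
    &+s\form_{\fp_+}+(1-s)\form_{\fp_-}+\form_{\fp_0'}
    +(2s-1)^2\form_{\fp_0''},
  \end{split}
\end{equation}
whenever $g$ is positive definite.  Up to exchanging $\fs_+$ and~$\fs_-$,
this happens in exactly two situations:
\begin{enumerate}
\item[(J$+$)] $\eps=1$, $\fg$ is compact and $0<s<1$, with $s\ne\frac12$ if
  $\fp_0\ne0$;
\item[(J$-$)] $\eps=-1$, $s>1$, and $\form$ is negative definite on
  $\fp_+\oplus\fp_0$ and positive definite on~$\fp_-$.
\end{enumerate}
We call these metrics \emph{joins}.

If one of $\fs_\pm$ is an ideal, then the other simple ideal already has
cohomogeneity one, and its moment map is a multiple of the projection to a
long subalgebra.  We regard any such moment map as that of a join, by
adjoining an ideal~$\su(2)$.

We write $\fg_\pm$ for the simple ideal containing~$\fs_\pm$ in the
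centraliser of~$\fs_\mp$.  It contains~$\fp_\pm$.  We say that it has
\emph{type~$C$} if its complexification is $\LSP(k,\C)$ for some
$k\geqslant1$.  Formula~\eqref{eq:join-mu} also makes sense on~$\fg^\C$ with
$s\in\C$; we then speak of a \emph{complex join}.

\subsection{Unitary Metrics}
\label{sec:unitary}
Let $\fg=\su(\eta)$ be the Lie algebra of the Hermitian form
$\diag(\eta_1,\eta_2,1,\dots,1)$ on~$\C^{n+1}$, where $\eta_j=\pm1$.  Put
$\delta=\eta_1\eta_2$ and $\inp XY=-\tr XY$.  In terms of the matrix entries
of $X\in\fg$, let $y_j=\im X_{jj}$ and $\sigma_2+i\sigma_3=2X_{12}$.  For
real $p,q$ and $\beta>0$ with $\beta^2=\delta pq$, set
\begin{equation}
  \label{eq:unitary-mu}
  \mu_1=py_1-qy_2,\qquad \mu_2=\beta\sigma_2,\qquad \mu_3=\beta\sigma_3 .
\end{equation}
Fix $m\in\R$ and let $(p,q)$ move on a line through $(1,1)$, by putting
\begin{equation*}
  p=1+m(q-1),\qquad D=\partial_q(pq)=p+mq,\qquad \sigma_1=my_1-y_2 .
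\end{equation*}
Let $\fh$ be the kernel of~$\sigma_1$ in
$\mathfrak s(\mathfrak u(1)\oplus\mathfrak u(1)\oplus\mathfrak u(n-1))$.

On the block diagonal matrices with blocks of sizes $2$ and $n-1$, a direct
calculation gives
\begin{align*}
  \eps\omega_1&=-dq\wedge\sigma_1
  +\tfrac12\delta(1-q)D\,\sigma_2\wedge\sigma_3,\\
  \eps\omega_2&=-\frac{\delta D}{2\beta}\,dq\wedge\sigma_2
  +\beta(1-q)\,\sigma_3\wedge\sigma_1,\\
  \eps\omega_3&=-\frac{\delta D}{2\beta}\,dq\wedge\sigma_3
  +\beta(1-q)\,\sigma_1\wedge\sigma_2 .
\end{align*}
On the remaining entries $\Omega_a=\inp{A_a\cdot}{\cdot}$, where $A_a$ acts
on each column $(X_{1j},X_{2j})$, $j\geqslant3$, by
\begin{equation}
  \label{eq:blocks}
  A_1=\begin{pmatrix}ip&0\\0&-iq\end{pmatrix},\quad
  A_2=\begin{pmatrix}0&\delta\beta\\-\beta&0\end{pmatrix},\quad
  A_3=\begin{pmatrix}0&i\delta\beta\\i\beta&0\end{pmatrix}.
\end{equation}
The matrices $\diag(p,q)^{-1}A_a$ satisfy the quaternion relations.  So
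Lemma~\ref{lem:converse} gives the \emph{unitary metric}
\begin{equation}
  \label{eq:unitary}
  \begin{split}
    \eps g={}&\frac{D\,dq^2}{2pq(1-q)}+\frac{2pq(1-q)}D\,\sigma_1^2
    +2\delta(1-q)D\,\abs{X_{12}}^2\\
    &+2\sum_{j\geqslant3}
    \bigl(\eta_1p\abs{X_{1j}}^2+\eta_2q\abs{X_{2j}}^2\bigr).
  \end{split}
\end{equation}
It is positive definite exactly when $pq(1-q)D\ne0$ and
\begin{equation}
  \label{eq:signs}
  \eps=\sign\bigl(pq(1-q)D\bigr),\qquad
  \eta_1=\eps\sign p,\qquad \eta_2=\eps\sign q .
\end{equation}
Exchanging the first two coordinates and rotating the frame replaces
$(p,q,m)$ by $(q,p,1/m)$.  For $m=1$ the metric is a join.

\section{Reduction to Rank Two}
\label{sec:reduction}
We return to the hypotheses of~\S\ref{sec:hypotheses} and write
$\mu=\mu(0)$.  We shall pass to the fixed-point set of the part of the
isotropy algebra that acts trivially on~$Q$, and then bound the rank of the
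algebra that acts there.

Let $\fk=\fh\cap\ker\mu$ and $\fh'=\fh\cap\fk^\perp$.  Then $\fh'$ commutes
with~$\fk$, and $\mu$ embeds it in $\so(3)$.  Its dimension~$d$ is therefore
$0$, $1$ or~$3$.  Let $\fc$ be the intersection of~$\fk^\perp$ with the
centraliser of~$\fk$.  This is a reductive subalgebra on which $\form$ is
non-degenerate.  It contains~$\fh'$ and, by equivariance, the
elements~$\mu_a$.  The space $\R\partial_t\oplus\fc/\fh'$ is the fixed space
of~$\fk$ in~$T_xM$, so it is quaternionic.  In particular the next lemma
applies to $\fc_0=\fc$.

\begin{lemma}
  \label{lem:split}
  Let $\fc_0\subset\fc$ be a non-degenerate subalgebra containing $\fh'$ and
  the~$\mu_a$, with $\dim\fc_0/\fh'$ odd.  Let
  $\fp=(\fk\oplus\fc_0)^\perp$ and $A_v=\ad\mu_v|_{\fp^\C}$.  Then
  $\R\partial_t\oplus\fc_0/\fh'$ and~$\fp$ are orthogonal quaternionic
  subspaces of~$T_xM$.  Each $A_u$ is invertible, and the kernel of
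  each~$A_w$ has half the dimension of~$\fp^\C$.
\end{lemma}

\begin{proof}
  We have $[\fc_0,\fp]\subset\fp$ and $\mu(\fp)=0$.  So
  $\Omega(\fc_0,\fp)=0$, and $\Omega_v=\inp{A_v\cdot}{\cdot}$ on~$\fp$.  The
  form $\Omega_u$ is degenerate on the odd-dimensional space $\fc_0/\fh'$,
  which must therefore contain~$X_u$.  By~\eqref{eq:flow},
  $\omega_a(\partial_t,\fp)=0$.  The two subspaces are thus orthogonal for
  each~$\omega_a$, hence quaternionic and orthogonal for~$g$.  The last
  assertion restates the ranks of $\omega_u$ and~$\omega_w$ on~$\fp$.
\end{proof}

Write $\dim\fc=4n_0-1+d$.  Then Lemma~\ref{lem:basic}(ii) holds on~$\fc$,
with $\fh'$ and~$n_0$ in place of $\fh$ and~$n$.  Consider the forms
$B_v(X,Y)=\inp{\mu_v}{[X,Y]}$ on~$\fc^\C$.  The kernel of~$B_v$ is the
centraliser of~$\mu_v$.  If $u,u',u''$ is an oriented orthonormal basis and
$w=u'+iu''$, then
\begin{equation}
  \label{eq:KKS}
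  B_u=\Omega_u+\mu_{u'}\wedge\mu_{u''},\qquad
  B_w=\Omega_w+i\mu_u\wedge\mu_w .
\end{equation}

We use the following linear algebra.  Adding $\xi\wedge\zeta$ to a
two-form~$\Theta$ changes its rank by at most two.  The rank goes up exactly
when $\xi$ and~$\zeta$ are independent on $\ker\Theta$, and the new kernel is
then $\ker\Theta\cap\ker\xi\cap\ker\zeta$.  Consequently the rank can go down
only if $\xi$ and~$\zeta$ both vanish on $\ker\Theta$.

\begin{lemma}
  \label{lem:orbit}
  The adjoint orbit of~$\mu_w$ in~$\fc^\C$ has dimension at most $2n_0+2$.
  If equality holds, then $\mu_w$ is nilpotent.
\end{lemma}

\begin{proof}
  The dimension is the rank of~$B_w$, and $\Omega_w$ has rank~$2n_0$.  In
  the case of equality, $\mu_w$ is orthogonal to its own centraliser.  So
  $\mu_w\in[\mu_w,\fc^\C]$, which implies that $\mu_w$ is nilpotent.
\end{proof}

\begin{proposition}
  \label{prop:core}
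  If $d=0$, then $\fc^\C=\Sl(2,\C)$.  If $d=1$, then $\fc^\C$ is
  $\gl(2,\C)$ or $\Sl(3,\C)$.  If $d=3$, then $\fc^\C$ is $\so(4,\C)$,
  $\so(5,\C)$ or~$\fg_2^\C$.
\end{proposition}

\begin{proof}
  The rank of~$\fc$ is at most $\dim\ker B_u$, and $\dim\ker\Omega_u=d+1$.
  If $d=3$, then $\mu_{u'}$ and~$\mu_{u''}$ are independent on~$\fh'$, so
  $\dim\ker B_u=2$.  If $d=1$ and $u\notin\mu(\fh')$, they do not both vanish
  on~$\fh'$, so $\dim\ker B_u\leqslant2$.  In both cases $\fc$ has rank at
  most two, and the list follows from $\dim\fc=4n_0-1+d$.

  If $d=0$, the rank is at most three, and it is odd because $\dim\fc$ is
  odd.  We must exclude rank three.  In that case the centraliser $\fz_u$
  of~$\mu_u$ has dimension exactly three for every~$u$, and $\Omega_u$ has
  larger rank than~$B_u$.  Hence $\mu_{u'}$ and~$\mu_{u''}$ are independent
  on~$\fz_u$, and their common kernel there is $\R X_u$.  So
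  $\mu(X_u)\in\R u$ for all~$u$.  As $X_u$ is linear in~$u$, we have
  $\mu(X_u)=\kappa u$ for a constant~$\kappa$.

  Let $f_1,f_2,f_3$ be real homogeneous generators of the invariant
  polynomials on~$\fc$, of degrees~$d_i$.  Define $\Phi\colon\R^3\to\R^3$ by
  $\Phi_i(v)=f_i(\mu_v)$.  By Kostant's theorem~\cite{Kostant}, the
  gradients of the~$f_i$ at the regular element~$\mu_u$ form a basis
  of~$\fz_u$.  The gradients of the~$\Phi_i$ at~$u$ are the images of this
  basis under~$\mu$.  In particular $\Phi$ is not identically zero.

  Let $e$ be a common multiple of the~$d_i$, and choose $u$ maximising the
  homogeneous function $\sum\Phi_i^{2e/d_i}$ on the unit sphere.  Its
  gradient there is a non-zero multiple of~$u$, and lies in $\mu(\fz_u)$.
  Therefore $\kappa\ne0$.  It follows that $\mu\colon\fz_u\to\R^3$ is an
  isomorphism for every~$u$, so $\Phi$ is a local diffeomorphism away from
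  the origin.

  Now $\Phi$ is weighted homogeneous and cannot vanish along a ray.  So it
  induces a local diffeomorphism from the sphere of rays to the sphere of
  weighted rays.  This is a covering of~$S^2$, hence a bijection, and so
  $\Phi$ is a bijection of $\R^3\setminus\{0\}$.  If $\fc$ is not Abelian, we
  may take $d_1=2$.  But then $\Phi(v)=(1,0,0)$ implies $\Phi(-v)=(1,0,0)$,
  a contradiction.

  If $\fc$ is Abelian, then $n_0=1$, so $\fp\ne0$.  The $A_v$ have a common
  eigenvector, and its eigenvalue is a real-linear map $\R^3\to\C$.  This map
  has a kernel, so some $A_u$ is singular, contrary to
  Lemma~\ref{lem:split}.
\end{proof}

\section{Classification of Moment Maps}
\label{sec:classification}
We take the three values of~$d$ in turn.  Note that in
Lemma~\ref{lem:split} the module~$\fp^\C$ has no trivial summand, since
$A_u$ is invertible.  Also $\fp\ne0$ whenever $\dim\fc_0/\fh'=3$, since
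$n\geqslant2$.

\subsection{The Case $d=0$}
\label{sec:d0}
A non-zero element of $\fc^\C=\Sl(2,\C)$ has a kernel of dimension at most
one on each irreducible module.  By Lemma~\ref{lem:split}, every summand
of~$\fp^\C$ is therefore two-dimensional and every $\mu_w$ is nilpotent.  So
$\inp{\mu_w}{\mu_w}=0$ for all null~$w$, and the Gram matrix of the~$\mu_a$
is scalar.  It is non-zero, as $\mu_u$ is not nilpotent.

Thus $\fc$ is a long subalgebra, and after a rotation of the frame $\mu$ is a
multiple of the projection to~$\fc$.  An ideal of~$\fg$ commuting with~$\fc$
lies in~$\fk$, so it is zero.  Hence $\fg$ is simple and $\mu$ is the moment
map of a join.

\subsection{The Case $d=3$}
\label{sec:d3}
Let $E_1,E_2,E_3\in\fh'$ be mapped by~$\mu$ to the standard basis.  The $X_a$
span a copy of the adjoint representation of~$\fh'$ in $\fc/\fh'$.  The
decompositions of~$\fc^\C$ under the conjugacy classes of subalgebras
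$\Sl(2,\C)$ have the following dimensions (see~\cite{CM}):
\begin{align*}
  \so(4,\C):&\quad 3+3\cdot1,\quad \mathbf{2\cdot3};\\
  \so(5,\C):&\quad 3+2\cdot2+3\cdot1,\quad \mathbf{3\cdot3+1},\quad 3+7;\\
  \fg_2^\C:&\quad 3+4\cdot2+3\cdot1,\quad 3+2\cdot4+3\cdot1,\quad
  \mathbf{3\cdot3+5},\quad 3+11.
\end{align*}
Here $a\cdot b$ means $a$ summands of dimension~$b$.  Only the classes in
bold have a second summand of dimension three.

\begin{lemma}
  \label{lem:so4}
  If $\fc^\C$ is $\so(4,\C)$ or $\so(5,\C)$, then either $\mu$ is the moment
  map of a join, or $\fg^\C$ is simple and $\mu$ is a complex join with
  $\fp_+=\fp_-=0$.
\end{lemma}

\begin{proof}
  We first find $\fc_0$ as in Lemma~\ref{lem:split} with
  $\fc_0^\C=\so(4,\C)$.  If $\fc^\C=\so(5,\C)$, then
  $\fc=\fh'\oplus(\R^3\otimes U)\oplus\R T$, where $U$ is a real plane with a
  non-degenerate symmetric form $(\cdot,\cdot)$ and $T$ spans $\so(U)$.  By
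  equivariance, $\mu(T)=0$, $\mu(v\otimes\xi)=(\nu,\xi)v$ for some
  $\nu\in U$, and $X_a=E_a\otimes\xi_0$ for some $\xi_0\ne0$.

  We have $\nu\ne0$, since otherwise $\Omega(T,\cdot)=0$.  The equation
  $\Omega_1(X_1,T)=0$ reads $(\nu,T\xi_0)=0$, so $\nu$ is a multiple
  of~$\xi_0$.  If $\xi_0$ were null, then $[X_2,X_3]$ and the $\mu(X_a)$
  would vanish, contradicting $\Omega_1(X_2,X_3)=\eps$.  So we may take
  $\fc_0=\fh'\oplus(\R^3\otimes\nu)$.

  Now write $\fc_0^\C=\fs_+^\C\oplus\fs_-^\C$, with $\fh'$ diagonal.
  Equivariance gives $\mu=s\pi_++(1-s)\pi_-$ for some $s\in\C$.  As
  $\Omega\ne0$ on~$\fc_0$, we have $s\ne0,1$.  Thus $\mu_w$ is a regular
  nilpotent element of~$\fc_0^\C$.  On the irreducible module
  $\C^j\otimes\C^k$ its kernel has dimension $\min(j,k)$.  For a non-trivial
  module this is at most half the dimension, with equality only if
  $\max(j,k)=2$.

  By Lemma~\ref{lem:split}, both $\fs_\pm^\C$ are subalgebras of long roots,
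  and $\fk$ is their common centraliser.  So $\mu$ is a complex join.  If
  conjugation preserves each~$\fs_\pm^\C$, then both real forms are compact,
  $s$ is real, and $\mu$ is the moment map of a join.  Otherwise conjugation
  exchanges $\fp_+^\C$ and~$\fp_-^\C$.  These spaces are orthogonal for the
  complex bilinear extension of~$g$, while $g(X,\overline X)>0$ for
  $X\ne0$.  Hence they vanish.  Then $\fp_0\ne0$, so $\fg^\C$ is simple.
\end{proof}

\begin{lemma}
  \label{lem:g2}
  If $\fc^\C=\fg_2^\C$, then $\fg=\fc$.  Up to an automorphism of~$\fg^\C$,
  the map~$\mu$ lies on an irreducible curve~$\mathcal C(\fg_2)$ which does
  not depend on the real form.
\end{lemma}

\begin{proof}
  Every $\fg_2^\C$-module has a zero weight, so $A_u$ can be invertible only
  if $\fp=0$.  Then $\fk$ is an ideal, so $\fg=\fc$ and $n_0=3$.

  The element $E=E_2+iE_3$ is subregular nilpotent, with an orbit of
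  dimension~$10$.  The eigenspace of $\ad E_1$ containing~$E$ is the space of
  binary cubics, and the centraliser of~$E_1$ in~$G_2^\C$ acts on it by all
  linear substitutions.  The open orbit consists of the cubics with distinct
  roots and contains~$E$, so we may take $E=x^3+y^3$.

  An equivariant map~$\mu$ is determined by $\mu_2+i\mu_3$.  This lies in the
  three-dimensional space of cubics that commute with~$E$.  That space
  contains~$E$ and is invariant under the substitutions
  $(x,y)\mapsto(e^{2\pi i/3}x,e^{-2\pi i/3}y)$ and $(x,y)\mapsto(y,x)$, which
  centralise~$\fh'$.  So it is spanned by $E$, $x^2y$ and~$xy^2$, and the
  last two are orthogonal to~$\fh'$.  As $\mu|_{\fh'}$ is prescribed,
  $\mu_2+i\mu_3$ is a fixed non-zero multiple of a cubic
  $x^3+\lambda_1x^2y+\lambda_2xy^2+y^3$.

  By Lemma~\ref{lem:orbit} its orbit has dimension at most~$8$, so the cubic
  has a repeated root.  It is therefore $(x-\zeta y)^2(x+\zeta^{-2}y)$ for
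  some $\zeta\in\C^*$.  This defines $\mathcal C(\fg_2)$.
\end{proof}

\subsection{The Case $d=1$}
\label{sec:d1}
Rotate the frame so that $\fh'=\R Y$ with $\mu(Y)=(1,0,0)$.  Equivariance
says that
\begin{equation*}
  [Y,\mu_1]=0,\qquad [Y,\mu_2]=\mu_3,\qquad [Y,\mu_3]=-\mu_2 .
\end{equation*}
Here $\mu_2\ne0$, since otherwise $\Omega_2=0$.  The element~$Y$ is
semi-simple with imaginary eigenvalues.  We say that $\mu$ \emph{splits} if
there is a subalgebra~$\fc_0$ as in Lemma~\ref{lem:split} with
$\fc_0^\C=\gl(2,\C)$.

\begin{lemma}
  \label{lem:sl3}
  If $\mu$ does not split, then $\fg^\C=\Sl(3,\C)$.  Up to an automorphism
  of~$\fg^\C$, the map~$\mu$ lies on an irreducible
  curve~$\mathcal C(\Sl_3)$ which does not depend on the real form.
\end{lemma}

\begin{proof}
  By Proposition~\ref{prop:core}, $\fc^\C=\Sl(3,\C)$ and $n_0=2$.  We use the
  form $-\tr XY$ on~$\fc$.  Lemma~\ref{lem:orbit} shows that if
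  $\mu_1+i\mu_2$ is regular, then it is nilpotent.

  If $i$ is a simple eigenvalue of $\ad Y$, then $Y$ is regular.  Its
  centraliser together with $\mu_2$ and~$\mu_3$ spans a subalgebra~$\fc_0$,
  so $\mu$ splits.  Otherwise, after reversing the sign of~$Y$ by a rotation
  of the frame if necessary, $Y$ is conjugate to $i\diag(1,0,-1)$ or to
  $\frac i3\diag(2,-1,-1)$.

  \emph{Suppose $Y=i\diag(1,0,-1)$.}  Then $\mu_1=i\diag(x_1,x_2,x_3)$ with
  $x_1-x_3=1$, and $-i(\mu_1+i\mu_2)$ is tridiagonal with diagonal
  entries~$x_j$.  Let $-\tau_j$ be the product of its entries in positions
  $(j,j+1)$ and $(j+1,j)$.

  Assume first that $\tau_1\tau_2=0$.  If conjugation preserves the
  subalgebra of each simple root, then one pair of off-diagonal entries
  vanishes and $\mu$ splits.  If conjugation exchanges these two subalgebras,
  then $\tau_1=\tau_2=0$ and $x_2-x_3=\overline{x_1-x_2}$.  The eigenvalues
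  are then the~$x_j$, which have distinct real parts.  So the matrix is
  regular and not nilpotent, which is impossible.

  Hence $\tau_1\tau_2\ne0$.  The matrix is then regular, so it is nilpotent
  and
  \begin{equation*}
    (z-x_1)(z-x_2)(z-x_3)+\tau_1(z-x_3)+\tau_2(z-x_1)=z^3 .
  \end{equation*}
  Setting $z=x_1$ and $z=x_3$ gives $\tau_1=x_1^3$ and $\tau_2=-x_3^3$.
  Conjugating by a diagonal matrix, we may make the entries $(j,j+1)$ equal
  to~$1$.  Then $\mu$ is determined by $x_1\in\C\setminus\{0,1\}$.  This
  defines $\mathcal C(\Sl_3)$.

  To see that $\fp=0$, restrict a non-trivial irreducible $\Sl(3,\C)$-module
  to the principal subalgebra $\so(3,\C)$.  All the summands have odd
  dimension, and at most one is trivial, since the pair is symmetric.  The
  dimension of the kernel of a regular nilpotent element is the number of
  summands.  This is less than half the dimension of the module, as there is
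  no irreducible module of dimension four.  So $\fp=0$ by
  Lemma~\ref{lem:split}, and $\fg=\fc$.

  \emph{Suppose $Y=\frac i3\diag(2,-1,-1)$.}  We show that $\mu$ splits.  The
  algebra~$\fc$ is $\su(3)$ or $\su(2,1)$, defined by a Hermitian form on
  $\C\oplus\C^2$ for which the first basis vector has length one.  Write
  $\xi^\dagger$ for the covector dual to $\xi\in\C^2$.  Then
  \begin{equation*}
    \mu_1=i\begin{pmatrix}1&0\\0&\Lambda\end{pmatrix},\qquad
    \mu_2=Z_\nu,\qquad\text{where}\quad
    Z_\xi=\begin{pmatrix}0&-\xi^\dagger\\\xi&0\end{pmatrix},
  \end{equation*}
  with $\nu\ne0$ and $\Lambda$ self-adjoint of trace~$-1$.  One computes
  \begin{equation}
    \label{eq:S}
    \Omega_1(Z_\xi,[Y,Z_\xi])=4\,\xi^\dagger S\xi,\qquad
    S=\tfrac12(1-\Lambda)-\nu\nu^\dagger .
  \end{equation}

  This Hermitian form must be definite.  Indeed,
  $\R\partial_t\oplus\fc/\fh'$ is the sum of the four-dimensional kernel
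  $V_0$ of~$Y$ and the space $V_1=\{Z_\xi\}$, on which $Y^2=-1$.  As $Y$
  commutes with~$J_1$ and rotates $J_2$ to~$J_3$, it acts on $J_2V_0$
  as~$J_1$.  So $J_2V_0=V_1$, and \eqref{eq:S} is $\eps g(Z_\xi,Z_\xi)$.

  If $\nu$ is an eigenvector of~$\Lambda$, it cannot be null, for then
  $\nu^\dagger S\nu=0$.  So the stabiliser of the line
  $\nu^\perp\subset\C^2$ is a subalgebra~$\fc_0$, and $\mu$ splits.

  If $\nu$ is not an eigenvector, then the first basis vector is cyclic for
  $\mu_1+i\mu_2$.  This element is therefore regular, hence nilpotent.
  Writing $\Delta=\det\Lambda$, we obtain
  \begin{equation*}
    \nu^\dagger\adj(z-\Lambda)\,\nu=z^3-(z-1)(z^2+z+\Delta)
    =(1-\Delta)z+\Delta .
  \end{equation*}
  Putting $z=1$ gives $\det S=\frac14(2+\Delta)-\frac12=\frac14\Delta$.
  Dividing by $z^2+z+\Delta$ and expanding at infinity shows that
  $\nu^\dagger\Lambda^j\nu$, for $j=0,1,2$, equals $1-\Delta$, $2\Delta-1$
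  and $\Delta^2-3\Delta+1$.  So the Gram determinant of the basis
  $\nu,\Lambda\nu$ is~$-\Delta^3$.  In this basis the form $\xi^\dagger S\xi$
  has determinant $-\Delta^4/4\leqslant0$, contradicting definiteness.
\end{proof}

\begin{lemma}
  \label{lem:gl2}
  If $\mu$ splits, then $\fg_1=[\fg,\fg]$ is simple and acts with
  cohomogeneity one.  The restriction $\mu|_{\fg_1}$ is the moment map of a
  join, or of a unitary metric with $m\ne1$.
\end{lemma}

\begin{proof}
  Let $\fs=[\fc_0,\fc_0]$, and let $W$ be the component of~$\mu_1$ in the
  centre of~$\fc_0$.  Let $E_1$ be the component of~$Y$ in~$\fs$.  Complete
  it to a basis with $[E_1,E_2]=E_3$, $[E_3,E_1]=E_2$ and
  $[E_2,E_3]=\delta E_1$, where $\delta=\pm1$.  We can arrange that $\mu$
  maps this basis to $(\lambda,0,0)$, $(0,\beta,0)$ and $(0,0,\beta)$, with
  $\beta>0$.  The vectors $X_2,X_3$ span the same plane as $E_2,E_3$, so
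  \begin{equation}
    \label{eq:nonzero}
    \Omega_1(E_2,E_3)=\delta\lambda-\beta^2\ne0 .
  \end{equation}

  The map $\ad W$ is skew and commutes with the~$A_a$.  By~\eqref{eq:recover}
  it preserves the metric on~$\fp$, so it is semi-simple with imaginary
  eigenvalues.  Decompose~$\fp^\C$ into irreducible $\fs^\C$-modules on which
  $W$ acts by scalars.  None is trivial, because $A_2$ is invertible.  On
  each, the kernel of $A_1+iA_2$ has dimension at most one.  By
  Lemma~\ref{lem:split}, all the summands are two-dimensional, and $A_1+iA_2$
  is singular on each of them.

  So $\fs^\C$ is the subalgebra of a long root in a simple
  ideal~$\fg_1^\C$, and $\fp\subset\fg_1$.  The centraliser of~$\fs$
  in~$\fg$ is the sum of~$\fk$ and the centre of~$\fc_0$.  Any other simple
  ideal lies in the derived algebra of this centraliser, hence in~$\fk$.
  Thus $\fg_1=[\fg,\fg]$.

  Suppose that $[W,\fp]=0$, so that $W$ is central in~$\fg$.  Singularity of
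  $A_1+iA_2$ gives $\lambda^2=\delta\beta^2$, so $\delta=1$.  After a
  rotation, $\mu|_{\fg_1}$ is $\lambda$ times the projection to~$\fs$.
  By~\eqref{eq:nonzero}, $\lambda\ne1$, so $E_1\notin\fh$ and $\fg_1$ maps
  onto $\fg/\fh$.  This is a join.

  Otherwise the component $W_1$ of~$W$ in~$\fg_1$ is non-zero and central in
  the centraliser of~$\fs$.  The centraliser of the subalgebra of a long root
  has a centre only in type~$A$~\cite{Wolf}.  Since $\dim\fp=4(n-1)$, we get
  $\fg_1^\C=\Sl(n+1,\C)$.  The derived algebra of the centraliser lies
  in~$\fk$, so it is $\su(n-1)$.  Also $E_1$ and~$W_1$ have imaginary
  eigenvalues.  Hence $\fg_1=\su(\eta)$, with $\fs$ in the upper left block.

  Now $\mu_1(W_1)=\inp{W_1}{W_1}\ne0$ and $[W_1,E_2]=0$, so
  $\Omega(W_1,E_2)\ne0$.  Thus $W_1\notin\fh$, and $\fg_1$ maps onto
  $\fg/\fh$.  The restriction of~$\mu$ has the form~\eqref{eq:unitary-mu},
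  with $p\ne q$ because $W_1\ne0$.  Singularity of $A_1+iA_2$
  in~\eqref{eq:blocks} is the equation $\beta^2=\delta pq$.  Exchanging the
  first two coordinates if necessary, we have $q\ne1$, and we put
  $m=(p-1)/(q-1)$.
\end{proof}

\section{Quaternionic K\"ahler Structures}
\label{sec:local}
The previous section has produced joins, unitary metrics, certain complex
joins and two exceptional curves.  We now show that the last two kinds are
locally symmetric, as are some of the joins.

\begin{proposition}
  \label{prop:symmetric}
  The metric is locally symmetric in each of the following cases\textup:
  \begin{enumerate}
  \item[(i)] $\mu$ is a real or complex join, $\fg^\C$ is simple and one
    of~$\fg_\pm$ has type~$C$\textup;
  \item[(ii)] $\mu$ is a join, $\fg$ is not simple and both $\fg_\pm$ have
    type~$C$\textup;
  \item[(iii)] $\mu$ lies on $\mathcal C(\Sl_3)$ or on $\mathcal C(\fg_2)$.
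  \end{enumerate}
\end{proposition}

\begin{table}[htbp]
  \begin{center}
    \begin{tabular}{|c|c|c|}
      \hline
      \vrule height 13pt width 0pt
      Compact form & Orbit of $\mu_w$ & Wolf space\\
      \hline\hline
      \vrule height 14pt width 0pt
      $\so(N)$, $N\geqslant5$ & $(3\,1^{N-3})$ &
      $\widetilde\Gr_4(\R^{N+1})$\\
      $\LSP(N)$, $N\geqslant2$ & $(2^21^{2N-4})$ & $\Gr_2(\C^{2N})$\\
      $\so(9)$ & $(2^41)$ & $F_4/Sp(3)Sp(1)$\\
      $\mathfrak f_4$ & short root & $E_6/SU(6)Sp(1)$\\
      $\LSP(k)\oplus\LSP(n+1-k)$ & minimal $\times$ minimal & $\HH P(n)$\\
      $\su(3)$ & regular nilpotent & $G_2/SO(4)$\\
      $\fg_2$ & short root & $\widetilde\Gr_4(\R^7)$\\
      \hline
    \end{tabular}
    \medskip
    \caption{Actions on Wolf spaces that come from shared orbits.}
    \label{tab:shared}
  \end{center}
\end{table}

\begin{proof}
  For each row of Table~\ref{tab:shared}, the compact group acts on the Wolf
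  space with cohomogeneity one, and for a generic frame $\mu_w$ lies in the
  nilpotent orbit shown; see \cite{BK} and
  \cite[Theorems 7.4 and~7.6]{DS}.

  The semi-simple part of the centraliser of the subalgebra of a long root is
  $A_{N-2}$ in~$A_N$, $A_1\oplus\so(N-4)$ in $\so(N)$ and $C_{N-1}$
  in~$C_N$.  In $G_2$, $F_4$, $E_6$, $E_7$ and~$E_8$ it is a short~$A_1$,
  $C_3$, $A_5$, $D_6$ and~$E_7$, respectively.  So, using $A_3=D_3$ and
  triality, the joins in (i) and~(ii) are those of the first five rows.  In
  each of these, the orbit shown is that of the sum of the two root vectors,
  and it determines the pair of roots up to conjugacy.

  Apply the results of~\S\ref{sec:classification} to these Wolf spaces.  For
  a unitary metric with $m\ne1$, the element $\mu_w$ is generically not
  nilpotent.  For a multiple of the projection to one long subalgebra, it is
  minimal nilpotent.  Also, $\Sl(3,\C)$ and~$\fg_2^\C$ have no orthogonal
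  long roots.  So the first five rows give the joins in (i) and~(ii), and the
  last two give points of $\mathcal C(\Sl_3)$ and $\mathcal C(\fg_2)$.

  By~\eqref{eq:flow}, $\mu_1'\ne0$.  Hence a normal geodesic of the Wolf
  space gives uncountably many points of the corresponding irreducible curve;
  in the first five rows this curve is the line $s\in\C$.  The result follows
  from Lemma~\ref{lem:permanence}.
\end{proof}

\begin{theorem}
  \label{thm:local}
  Let $M$ be a connected quaternionic K\"ahler manifold of dimension
  $4n\geqslant8$ and non-zero scalar curvature, not necessarily complete.
  Suppose that a connected Lie group with reductive Lie algebra~$\fg$ acts
  effectively, properly and isometrically, and that the orbit of~$x$ is a
  hypersurface.

  Then $[\fg,\fg]$ also acts with cohomogeneity one and, after scaling, one
  of the following holds\textup:
  \begin{enumerate}
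  \item[(i)] $M$ is locally symmetric\textup;
  \item[(ii)] near~$x$ the metric is a join~\eqref{eq:join}\textup;
  \item[(iii)] near~$x$ the metric is a unitary metric~\eqref{eq:unitary}
    with $m\ne1$.
  \end{enumerate}
  In \textup{(ii)} and~\textup{(iii)} the identification is equivariant for
  $[\fg,\fg]$.  Conversely, \eqref{eq:join} and~\eqref{eq:unitary} are
  quaternionic K\"ahler wherever they are positive definite.
\end{theorem}

\begin{proof}
  Combine Proposition~\ref{prop:core} with \S\ref{sec:d0} and
  Lemmas~\ref{lem:so4}--\ref{lem:gl2}.  A complex join with $\fp_\pm=0$ has
  $\fg_\pm$ of type~$C$.  So Proposition~\ref{prop:symmetric} and analyticity
  give~(i), unless $\mu(0)$ has the form \eqref{eq:join-mu}, with $s$ real,
  or~\eqref{eq:unitary-mu}.

  In these cases the forms~$\Omega_a$ at~$x$ are those computed
  in~\S\ref{sec:families}.  They determine~$\eps$ and the metric on~$\fp$, so
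  the parameters lie in a range where the model is positive definite.
  Proposition~\ref{prop:unique} now identifies the two germs.  The converse
  was proved in~\S\ref{sec:families}.
\end{proof}

\begin{remark}
  The element $\mu_w$ fails to be nilpotent only for the unitary metrics.  So
  of the four principal orbits listed in \cite[Theorem~7.1(iii)]{DS}, only
  $SU(n+1)/U(n-1)$ occurs in dimensions $4n\geqslant8$, even for incomplete
  metrics.  This answers the first question in \cite[Remark~7.2]{DS}.
\end{remark}

\section{Complete Metrics}
\label{sec:complete}
We now decide which of the local metrics have smooth completions.  If $M$ is
complete, the normal geodesic is defined for all time.  By
Proposition~\ref{prop:unique}, the parameter $s$ or~$q$ then runs through the
whole of an interval on which the model is non-degenerate, and any finite
end-point is reached in finite time.  The same holds on a compact orbifold,
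if we work in orbifold charts.

\begin{lemma}
  \label{lem:ends}
  Suppose that $M$ is a complete manifold or a compact orbifold.

  \textup{(i)} For a join, if $s=1$ is an end-point of the interval, then
  $\fg_-$ has type~$C$.  If $s=0$ is an end-point, then $\fg_+$ has type~$C$.

  \textup{(ii)} For a unitary metric with $m\ne1$ we have, after exchanging
  the first two coordinates if necessary, one of the following\textup:
  \begin{equation*}
    \begin{array}{llll}
      \textup{(A)}\quad 0<q<1, & -1\leqslant m<1, & \eps=1,
      & \eta_1=\eta_2=1;\\
      \textup{(B)}\quad q<0, & m>1, & \eps=-1, & \eta_1=\eta_2=1;\\
      \textup{(C)}\quad q<0, & m\leqslant0, & \eps=-1,
      & \eta_1=-1,\ \eta_2=1;\\
      \textup{(D)}\quad q>1, & 0\leqslant m<1, & \eps=-1, & \eta_1=\eta_2=-1.
    \end{array}
  \end{equation*}

  \textup{(iii)} In case \textup{(B)}, if $M$ is a manifold, then $m$ is an
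  integer.
\end{lemma}

\begin{proof}
  (i) Let $t$ be the distance from the end-point $s=1$, which lies on a
  singular orbit.  The isotropy algebra there has an open orbit in the unit
  normal sphere.  The round metric on that orbit is the limit of $t^{-2}g$ on
  the Killing fields that vanish at $t=0$.  Since $\abs{1-s}\sim t^2/4$, this
  limit is $\frac14(\sum\sigma_a^2+\form_{\fp_-})$.  That is the homogeneous
  $3$-Sasakian metric over the Wolf space of~$\fg_-$.  It has constant
  curvature only if the Wolf space is $\HH P(k-1)$, that is, if
  $\fg_-=\LSP(k)$.  The end-point $s=0$ is treated in the same way.

  (ii) An end-point with $D=0$ and $pq(1-q)\ne0$ is impossible, because the
  coefficient of~$\sigma_1^2$ is unbounded there.  If $m\ne0$, the zero
  of~$D$ is the mid-point of the zeros of $p$ and~$q$.  If $m=0$, then
  $p=D=1$.  So, up to the exchange, the interval is $(0,1)$, $(-\infty,0)$
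  or $(1,\infty)$.  Requiring that $p$ and~$D$ have no zero in it gives the
  stated ranges; in the last case we use the exchange to make $m\leqslant1$.
  The signs come from~\eqref{eq:signs}.

  (iii) The group $SU(n+1)$ acts on~$M$.  At $q=0$ its subgroup
  $K=S(U(1)\times U(n))$ fixes a point and acts on the normal
  space~$\R^{2n}$.  The subgroup $SU(n)$ is transitive on the unit sphere, so
  it acts by the standard representation.  Hence $(\lambda,A)\in K$ acts as
  $\lambda^{-j}A$ for some integer~$j$.  As $\fh$ fixes a non-zero vector,
  $m$ is an integer.
\end{proof}

Here are the complete models.  All have $\eps=-1$.

\emph{The spaces $J(N,k)$.}  Let $N$ be a quaternionic K\"ahler symmetric
space of non-compact type and dimension $4(n-k)$, with $1\leqslant k<n$.  As
$N$ is contractible, the frame bundle of its quaternionic bundle lifts to an
$Sp(1)$-bundle with connection.  Let $J(N,k)$ be the associated bundle with
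fibre the hyperbolic space $\HH H(k)$, on which $Sp(1)$ acts through the
isotropy group $Sp(k)Sp(1)$ of an origin.  Give it the fibre metric on
vertical vectors and $\cosh^2(t/2)\,g_N$ on horizontal vectors, where $t$ is
the distance from the origin in the fibre.  This metric is smooth and
complete.  It is the join~(J$-$) with $\fg_+$ the isometry algebra of~$N$,
$\fg_-=\LSP(k)$ and $s=\cosh^2(t/2)$.

\emph{The spaces $\mathcal E_m$.}  In case~(B) with $m$ an integer, or in
case~(C), let $\mathcal E_m$ be the homogeneous vector bundle over $\C P(n)$
or $\C H(n)$ associated to the representation
$(\lambda,A)\mapsto\lambda^{-m}A$ of $S(U(1)\times U(n))$ on~$\C^n$.  In
case~(C) we pass to universal covering groups.  In case~(B) the bundle is
$T\C P(n)\otimes\mathcal O(m-1)$.

\emph{The spaces $\mathcal F_m$.}  In case~(D), let $\mathcal F_m$ be the
homogeneous vector bundle over $SU(2,n-1)/S(U(2)\times U(n-1))$ associated to
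the representation $A\mapsto(\det A)^{-1/(1+m)}A$ of $U(2)$ on~$\C^2$, again
after passing to universal covering groups.

\begin{lemma}
  \label{lem:smooth}
  The metric~\eqref{eq:unitary} extends to a complete quaternionic K\"ahler
  metric on $\mathcal E_m$ and on~$\mathcal F_m$.
\end{lemma}

\begin{proof}
  Let $Z$ be the tautological section over the total space, let
  $\rho=\abs Z$, and let $\nabla$ be the canonical connection.  The one-forms
  $\rho\,d\rho$ and $\rho^2\sigma_1$ are smooth, being constant multiples of
  the real and imaginary parts of $\inp{\nabla Z}Z$.

  On $\mathcal E_m$ put $\rho^2=-2q$ and $\phi=p(1-q)/D$.  Then
  \begin{align*}
    \abs{\nabla Z}^2&=d\rho^2+\rho^2\sigma_1^2
    +\rho^2{\textstyle\sum_{j\geqslant3}}\abs{X_{2j}}^2,\\
    g&=\abs{\nabla Z}^2+2\abs p{\textstyle\sum_{j\geqslant2}}\abs{X_{1j}}^2\\
    &\quad+(\phi^{-1}-1)\,d\rho^2+(\phi-1)\rho^2\sigma_1^2
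    +2\bigl(\abs{(1-q)D}-\abs p\bigr)\abs{X_{12}}^2 .
  \end{align*}
  The first two terms of~$g$ form a smooth metric.  In the other three, the
  bracketed factors are smooth functions of~$\rho^2$ that vanish at zero.  The
  tensor $\rho^2\abs{X_{12}}^2$ is smooth, being the squared modulus of the
  contraction of~$Z$ with a vector on the base.  So $g$ is smooth.

  On $\mathcal F_m$ put $D_0=1+m$ and $\rho^2=2D_0(q-1)$.  Then
  \begin{align*}
    \abs{\nabla Z}^2&=d\rho^2+\rho^2\sigma_1^2/D_0^2+\rho^2\abs{X_{12}}^2,\\
    g&=\frac D{D_0}\abs{\nabla Z}^2
    +2q{\textstyle\sum_{j\geqslant3}}
    \bigl(\abs{X_{1j}}^2+\abs{X_{2j}}^2\bigr)\\
    &\quad+f_1\,d\rho^2+f_2\,\rho^2\sigma_1^2
    +2(p-q){\textstyle\sum_{j\geqslant3}}\abs{X_{1j}}^2,
  \end{align*}
  where $f_1$, $f_2$ and $p-q$ are smooth functions of~$\rho^2$ that vanish
  at zero.  The same argument applies.

  The extended metrics are Einstein, hence analytic, on simply-connected
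  manifolds, so they are quaternionic K\"ahler everywhere.  They are complete
  because the coefficient of~$dq^2$ is asymptotic to a multiple of~$q^{-2}$
  as $\abs q\to\infty$.
\end{proof}

Each model carries a proper cohomogeneity-one action of a reductive group.
For $\mathcal E_m$ and~$\mathcal F_m$ one adjoins scalar multiplication in
the fibres; the resulting group of isometries is transitive on the zero
section with compact isotropy.

\begin{theorem}
  \label{thm:complete}
  Let $M$ be a complete connected quaternionic K\"ahler manifold of dimension
  $4n\geqslant8$ and non-zero scalar curvature, on which a connected reductive
  group~$G$ acts effectively, properly and isometrically with cohomogeneity
  one.  Then, up to scale, the universal cover of~$M$ is a symmetric space or
  one of the spaces in Table~\ref{tab:complete}.

  If $G$ is compact and the scalar curvature is negative, then $M$ itself is
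  $\HH H(n)$ or $\mathcal E_m$ for an integer $m\geqslant2$.
\end{theorem}

\begin{table}[htbp]
  \begin{center}
    \begin{tabular}{|c|c|c|c|}
      \hline
      \vrule height 12pt width 0pt
      Space & Base & Fibre & Parameter\\
      \hline\hline
      \vrule height 13pt width 0pt
      $J(N,k)$ & $N$ & $\HH^k$ & $1\leqslant k<n$\\
      $\mathcal E_m$ & $\C P(n)$ & $\C^n$ & $m=2,3,\dots$\\
      $\mathcal E_m$ & $\C H(n)$ & $\C^n$ & $m\in(-\infty,0]$\\
      $\mathcal F_m$ & $SU(2,n-1)/S(U(2)\times U(n-1))$ & $\C^2$ &
      $m\in[0,1)$\\
      \hline
    \end{tabular}
    \medskip
    \caption{Complete metrics of negative scalar curvature.  Some special
    members, such as $J(\HH H(n-k),k)$, are symmetric.}
    \label{tab:complete}
  \end{center}
\end{table}

\begin{proof}
  If $\eps=1$, then $M$ and~$G$ are compact.  The semi-simple part of~$G$ has
  cohomogeneity one by Theorem~\ref{thm:local}, so $M$ is symmetric
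  by~\cite{DS}.

  Let $\eps=-1$.  Complete simply-connected analytic Riemannian manifolds
  that contain isometric open sets are isometric \cite[\S VI.6]{KN}.  So it is
  enough to identify the germ, using Theorem~\ref{thm:local}.  A join is of
  type~(J$-$), and $\fg_-=\LSP(k)$ by Lemma~\ref{lem:ends}(i).  If $\fg$ is
  simple, the metric is locally symmetric by
  Proposition~\ref{prop:symmetric}.  Otherwise $\fg=\fg_+\oplus\LSP(k)$, and
  the metric is that of $\HH H(n)$ if $\fg_+=\fs_+$, and that of $J(N,k)$ if
  not.  A unitary metric is that of $\mathcal E_m$ or~$\mathcal F_m$, by
  Lemma~\ref{lem:ends}(ii) and~(iii).

  If $G$ is compact, only the symmetric case and case~(B) remain.  A compact
  semi-simple group acts on the universal cover with cohomogeneity one,
  commuting with the deck transformations.  In the symmetric case it has a
  fixed point and is transitive on the spheres about that point.  So the
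  cover has rank one and is $\HH H(n)$.  The fixed point is unique, so there
  are no non-trivial deck transformations.  In case~(B), a deck
  transformation restricts to an $SU(n+1)$-equivariant map of the zero section
  $\C P(n)$.  Such a map is the identity, so again the deck group is trivial.
\end{proof}

\begin{remark}
  For $m\geqslant2$, the zero section of~$\mathcal E_m$ has self-intersection
  number $1+m+\dots+m^n$.  So these manifolds are pairwise non-homeomorphic,
  and none of them is symmetric.
\end{remark}

\section{Orbifolds}
\label{sec:orbifolds}
In positive scalar curvature, the non-symmetric examples appear as
orbifolds.  Let $k,\ell$ be coprime positive integers.  Let
$\mathcal S_n(k,\ell)$ be the $3$-Sasakian reduction of the unit sphere in
$\HH^{n+1}\oplus\HH$ by the circle acting with weights $(k,\dots,k,\ell)$
\cite{BGM}.  Its quotient $\mathcal X_n(k,\ell)$ by $Sp(1)$ is the
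quaternionic K\"ahler orbifold of~\cite{GL}.  The zero set of the moment map
of the circle is diffeomorphic to the Stiefel manifold of two-frames
in~$\C^{n+2}$.  This is simply-connected, so both quotients are
simply-connected as orbifolds.

\begin{lemma}
  \label{lem:GL}
  The group $SU(n+1)$ acts on $\mathcal X_n(k,\ell)$ with cohomogeneity one,
  and the metric is the unitary metric of case~\textup{(A)} with
  $m=(k-\ell)/(k+\ell)$.  The value $m=-1$ gives $\HH P(n)$.
\end{lemma}

\begin{proof}
  At a point $(\xi,\xi_0)$ of the sphere, the moment map for $\su(n+1)$ is
  $X\mapsto2\xi^*X\xi\in\im\HH$, and it descends to the reduction.  Take
  \begin{equation*}
    \xi=\bigl(\sqrt{p/2},\ \sqrt{q/2}\,j,\ 0,\dots,0\bigr),\qquad
    \xi_0=\sqrt{1-(p+q)/2}\;j .
  \end{equation*}
  Then $2\xi^*X\xi=(py_1-qy_2)\,i+2\sqrt{pq}\,X_{12}\,j$, which
  is~\eqref{eq:unitary-mu}.  The moment map of the circle vanishes when
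  $k(p-q)=\ell(2-p-q)$, that is, when $p-1=m(q-1)$.  For $0<q<1$, the kernel
  of~$\Omega$ has codimension $4n-1$, so the orbit is a hypersurface.  Now
  apply Proposition~\ref{prop:unique}.  The same calculation on the unit
  sphere of~$\HH^{n+1}$, where $p+q=2$, gives $m=-1$.
\end{proof}

\begin{lemma}
  \label{lem:continuation}
  Two compact connected oriented Einstein orbifolds that contain isometric
  open sets have isometric universal orbifold covers.
\end{lemma}

\begin{proof}
  The bundles of oriented orthonormal frames are compact analytic manifolds
  with analytic parallelisms.  A local isometry induces a local isomorphism
  of the parallelisms.  This extends to an isomorphism of the universal
  covers, by \cite[\S VI.6]{KN} applied to the complete flat connections that
  the parallelisms define.  The extension commutes with the action of the
  spin group, and the quotients by that group are the universal orbifold
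  covers.
\end{proof}

\begin{theorem}
  \label{thm:orbifold}
  Let $M$ be a compact connected quaternionic K\"ahler orbifold of dimension
  $4n\geqslant8$ and non-zero scalar curvature, on which a compact Lie group
  acts isometrically with cohomogeneity one.  Then, up to scale, $M$ is a
  finite quotient of a Wolf space or of one of the orbifolds
  $\mathcal X_n(k,\ell)$.
\end{theorem}

\begin{proof}
  The scalar curvature is positive by Bochner's theorem, and the orbifold
  fundamental group is finite by Myers' theorem.  Apply
  Theorem~\ref{thm:local} to the smooth part of~$M$.

  Suppose that the metric is a join.  If $\fg$ is simple, at least one of
  $s=0$ and $s=1$ is an end-point of the interval.  If $\fg$ is not simple,
  then $\fp_0=0$ and both are end-points.  In either case
  Lemma~\ref{lem:ends}(i) and Proposition~\ref{prop:symmetric} show that $M$
  is locally symmetric.

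  A unitary metric is in case~(A).  Here $m$ is rational, because $\fh$ is the
  Lie algebra of a closed subgroup of $SU(n+1)$.  So $m=-1$ or
  $m=(k-\ell)/(k+\ell)$ for coprime positive integers $k,\ell$.  The theorem
  follows from Lemmas \ref{lem:GL} and~\ref{lem:continuation}.
\end{proof}

\section{Three-Sasakian Structures}
\label{sec:3S}
A compact $3$-Sasakian manifold~$S$ carries a locally free action of $Sp(1)$
whose quotient is a quaternionic K\"ahler orbifold of positive scalar
curvature.  Locally, $S$ is the bundle of frames of~$Q$ with its canonical
metric~\cite{BGM}.  The case where the group of $3$-Sasakian symmetries has
cohomogeneity one was settled in \cite[Theorem~9.4]{DS}.  We can now treat the
full isometry group.

\begin{theorem}
  \label{thm:3S}
  Let $S$ be a compact connected $3$-Sasakian manifold of dimension
  $4n+3\geqslant11$ whose isometry group acts with cohomogeneity one.  Then
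  the universal cover of~$S$ is either homogeneous or isometric to
  $\mathcal S_n(1,\ell)$ for some $\ell\geqslant2$.  In particular, if $S$ is
  simply-connected, then $S=\mathcal S_n(1,\ell)$.
\end{theorem}

\begin{proof}
  We may assume that $S$ does not have constant curvature.  By Tanno's theorem
  (see \cite{Tanno,BGM}), the identity component of the isometry group is then
  generated by $Sp(1)$ and $3$-Sasakian symmetries.  So the latter act with
  cohomogeneity one on $S/Sp(1)$.

  By Theorem~\ref{thm:orbifold}, an open set of~$S$ is isometric to an open
  set of a homogeneous $3$-Sasakian manifold or of some
  $\mathcal S_n(k,\ell)$.  By Lemma~\ref{lem:continuation}, the universal
  cover of~$S$ is homogeneous or equal to $\mathcal S_n(k,\ell)$.  The zero
  set of the moment map of the circle contains points with $\xi_0=0$, and
  their stabiliser is~$\mathbb Z/k$.  As the universal cover is a manifold,
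  $k=1$.  Finally, $\mathcal S_n(1,1)$ is homogeneous.
\end{proof}

\begin{remark}
  The bound on the dimension is sharp.  Hitchin's four-dimensional orbifolds
  give further $3$-Sasakian $7$-manifolds of cohomogeneity one, including the
  series $P_k$ of Grove, Wilking \& Ziller~\cite{GWZ}.  Our argument breaks
  down there in~\S\ref{sec:d0}: when $n=1$ the module~$\fp$ is zero, and
  nothing forces $\mu_w$ to be nilpotent.
\end{remark}

\end{document}
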